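\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hh}{\hat h}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Colliding critical orbits]{Colliding critical orbits and the Zilber--Pink problem for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

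\begin{abstract}
Let $\M_d$ be the moduli space of rational maps of degree $d\geq 2$. We prove the Zilber--Pink statement for complex curves in $\M_d$ that are not defined over $\Qbar$: if the critical points are dynamically independent along the curve, then only finitely many of its points satisfy two independent critical orbit relations. More generally, a subvariety of dimension at least $2$ with independent critical points contains only finitely many hypersurfaces with two such relations. The main difficulty comes from collisions $f^n(c)=f^n(c')$, which make no canonical height small. We show that, on every such subvariety, the locus where two given orbits first collide at time $n$ is irreducible for all large $n$. The case of curves defined over $\Qbar$ is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 2$, and let $\M_d$ be the moduli space of complex rational maps $f:\bP^1\to\bP^1$ of degree $d$. Write $\zeta(f)$ for the number of infinite grand orbits of $f$ that contain a critical point. Its largest value is $2d-2$, each independent relation $f^m(c)=f^n(c')$ among the critical points lowers it by one, and it vanishes exactly when $f$ is postcritically finite (PCF). Set
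$$\M_d^{[k]}=\{[f]\in \M_d:\ \zeta(f)\leq 2d-2-k\}.$$
Away from the flexible Latt\`es maps, this is a countable union of subvarieties of codimension $k$ \cite{LSS}. List the critical points $c_1,\ldots,c_{2d-2}$ with multiplicity. We call them {\bf independent} if, for all $i\neq j$, the orbit of $(c_i,c_j)$ under $f\times f$ is Zariski dense in $\bP^1\times\bP^1$. An irreducible subvariety of $\M_d$ is {\bf non-special} if one of its maps, equivalently a very general one, has independent critical points.

The Zilber--Pink principle predicts that a non-special curve meets $\M_d^{[2]}$ in a finite set. For $d=2$ this is the dynamical Andr\'e--Oort statement for curves. For $d\geq3$ it asks for much more, since $\M_d^{[2]}$ has positive dimension and contains maps with no preperiodic critical point at all. We prove the prediction for every curve that is not defined over $\Qbar$.

\begin{theorem}\label{curves}
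Let $C\subset\M_d$ be a non-special irreducible complex curve that is not defined over $\Qbar$. Then $C\cap\M_d^{[2]}$ is finite.
\end{theorem}

\begin{theorem}\label{hypersurfaces}
Let $X\subset\M_d$ be a non-special irreducible complex subvariety of dimension at least $2$. Then only finitely many irreducible hypersurfaces of $X$ are contained in $\M_d^{[2]}$.
\end{theorem}

\begin{example}
Suppose that $f$ has $2d-2$ attracting cycles whose multipliers are nonzero and multiplicatively independent. Each cycle attracts one critical point, and that point has infinite orbit. A periodic curve containing the tail of the orbit of $(c_i,c_j)$ would have a periodic branch at a pair of attracting points, and this would force a multiplicative relation. So every irreducible subvariety through $[f]$ is non-special. If $S$ is such a surface, fibered over a curve and with everything defined over $\Qbar$, then Theorem \ref{curves} applies to the components of the fiber over each transcendental point.
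\end{example}

If a critical point is preperiodic, or if $f^m(c)=f^n(c')$ with $|m-n|$ large, then one canonical height is small. If $m-n$ stays bounded, we speak of a {\bf collision}. A collision only makes two heights comparable, so the equidistribution of small points does not apply. The proofs rest on a description of the collision loci, which includes the following Bertini theorem. No transversality is assumed on $X$.

\begin{theorem}\label{irreducible}
Let $X$ be an irreducible complex variety of dimension at least $2$ that parameterizes an algebraic family $f$ with marked critical points. Assume that $X\to\M_d$ has finite fibers and non-special image. Fix $i\neq j$ and $s\geq0$. Then for all sufficiently large $n$, the set
$$\{t\in X:\ f_t^{n+s}(c_i)=f_t^n(c_j),\ \ f_t^{n+s-1}(c_i)\neq f_t^{n-1}(c_j)\}$$
is nonempty and irreducible.
\end{theorem}

\subsection{History and context}
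Baker and DeMarco \cite{BD} conjectured that subvarieties of $\M_d$ with a Zariski-dense set of PCF maps are cut out by critical orbit relations. For curves, this was proved by Favre and Gauthier \cite{FG} for polynomials and by Ji and Xie \cite{JX1} for rational maps. DeMarco, Mavraki and Ye \cite{DMY} proved that only finitely many such subvarieties have positive dimension and bounded degree. All of these results concern points of small height, as does the general conjecture of \cite{DM1}.

In algebraic tori, the counterparts of Theorems \ref{curves} and \ref{hypersurfaces} go back to Bombieri, Masser and Zannier \cite{BMZ}; see also \cite{CGMM}. In dynamics, Ghioca and Nguyen \cite{GN} studied a Zilber--Pink problem for periodic subvarieties of a fixed split polynomial map. Ghioca and Shadgar \cite{GS} study orbits that land on a given target, which is again a condition of small height. Collisions in our sense were considered in \cite{DGKNTY}. There the collision parameters on a curve over $\Qbar$ are conjectured to have bounded height, and this is proved for certain unicritical examples. Remark \ref{height} gives a function field version of that bound.

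We also need that the bifurcation currents of two independent critical points have nonzero wedge product (Corollary \ref{big}). Statements of this kind are asked for at the end of the introduction of \cite{DMY}, and dynamical relations and higher bifurcations are the subject of the recent preprint \cite{DM2}. We claim no novelty for that corollary or for Proposition \ref{rigid}(1). We prove them because our argument needs the stronger Proposition \ref{rigid}(2).

\subsection{Proof strategy}
We reduce to curves $Z$ on a surface $S$. Suppose that two marked points $a,b$ first collide along $Z$ at a large time $n$. A fixed number of steps before the collision, the pair of points lies on a curve of genus at least $2$. This gives a family of pointed curves over $Z$, and the Milnor--Wood inequality bounds the genus of $Z$ from below. The Hodge index theorem on $S$ bounds it from above. The two bounds agree to leading order, which forces $Z$ to be almost the whole collision divisor. This use of the Milnor--Wood inequality follows ideas of Morita \cite{Mo} and Smith \cite{Sm} on surface bundles and Lefschetz fibrations. It plays the role of Yamanoi's $abc$ theorem with moving targets \cite{Ya}.

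If a second pair $a',b'$ collides along the same curves, then the two collision divisors almost coincide. We deduce an identity $T_a+T_b=\kappa(T_{a'}+T_{b'})$ between bifurcation currents. To rule it out, we magnify the parameter space at a map for which $a$ and $b$ lie in hyperbolic Cantor sets. Magnification at prerepelling parameters is used in \cite{BE,DMY}, and it is combined with the rigidity of local symmetries of Julia sets in \cite{JX1}. We follow both ideas.

\subsection{Questions}
Our results fall short of the full Zilber--Pink statement in the following ways.

\begin{question}
Does Theorem \ref{curves} hold for curves defined over $\Qbar$? The analogue of our genus bound would be a form of the $abc$ conjecture over number fields.
\end{question}

\begin{question}
Does Theorem \ref{hypersurfaces} extend to atypical subvarieties of $X$ of every positive dimension? Does it extend to special ambient varieties, such as the space of polynomials, and to relations that come from symmetries?
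\end{question}

\bigskip
\section{Background on families and their heights}

\subsection{Families and bifurcation currents}
A {\bf family} will mean an algebraic family $f$ of degree $d$, with marked critical points, over a smooth irreducible closed subvariety $X\subset\C^N$, such that $X\to\M_d$ has finite fibers. A {\bf marked point} is an iterate $a=f^s(c_i)$, and we say that it {\bf belongs} to $c_i$. We write $a_n=f^n(a)$ and $\ell(t)=1+\log^+\|t\|$. The letter $C$ denotes constants that depend only on the family and the marked points, unless a subscript shows more.

After shrinking $X$, we choose a homogeneous lift $F$ of $f$ with regular coefficients and invertible resultant, and regular lifts $\tilde a:X\to\C^2\setminus\{0\}$. Put $\tilde a_n=F^n(\tilde a)$. By the Nullstellensatz, $|\log\|F_t(P)\|-d\log\|P\||\leq C\ell(t)$. So $G_t=\lim d^{-n}\log\|F^n_t\|$ exists, and $g_a(t)=G_t(\tilde a(t))$ is a continuous plurisubharmonic (psh) function with
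\begin{equation}\label{green}
\big|g_a-d^{-n}\log\|\tilde a_n\|\big|\leq Cd^{-n}\ell .
\end{equation}
The {\bf bifurcation current} of $a$ is $T_a=dd^cg_a=\lim d^{-n}a_n^*\omega$, where $\omega$ is the Fubini--Study form. The sequence $(a_n)$ is normal off $\supp T_a$. If $\hat T$ is the current on $X\times\bP^1$ with potential $G$, then $d^nT_a=(\mathrm{id},a_n)^*\hat T$.

For an irreducible curve $Y\subset X$, let $\hh_a(Y)=\lim d^{-n}\deg(a_n|_Y)$. This is the mass of $T_a$ on $Y$, and
\begin{equation}\label{degree}
|\deg (a_n|_Y)-d^n\hh_a(Y)|\leq C\deg Y .
\end{equation}
It vanishes if and only if $a$ is preperiodic along $Y$ \cite[Theorem 2.5]{DF}.

\subsection{Divisors at infinity}\label{divisors}
Let $X=S$ be a surface. A {\bf model} is a smooth projective compactification of $S$ that dominates its closure in $\bP^N$. Let $\partial$ be the pullback of the hyperplane at infinity. It is big and nef, and $\deg Y=\partial\cdot Y$. Curves in $S$ are identified with their closures in a model.

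On a model where $a_n$ is a morphism, the polar divisor $A_n$ of $\tilde a_n$ is nef and $A_n^2=0$. On any model, the polar divisors of $\tilde a_n$, divided by $d^n$, converge to a real divisor $L_a$ supported at infinity. These limits are compatible with pushforward. By \eqref{green}, on a model where $a_n$ is a morphism we have
\begin{equation}\label{approx}
-Cd^{-n}\partial\leq L_a-d^{-n}A_n\leq Cd^{-n}\partial .
\end{equation}
So $L_a\cdot H$ is defined for a divisor $H$ on any model, and we put $L_a\cdot L_b=\lim d^{-2n}A_n\cdot B_n$, where $B_n$ is the polar divisor of $\tilde b_n$. In particular $L_a^2=0$. The comparison of Monge--Amp\`ere masses for functions of logarithmic growth, applied to \eqref{green}, gives
\begin{equation}\label{mass}
L_a\cdot L_b=\int_ST_a\wedge T_b,
\end{equation}
and shows that $L_a\cdot\partial>0$ when $T_a\neq0$. See \cite{GV,YZ} for the general theory. We use the Hodge index theorem in this form: if $M^2>0$ and $N\cdot M=0$, then $N^2\leq0$ and
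\begin{equation}\label{hodge}
(N\cdot H)^2\leq -N^2\left((H\cdot M)^2/M^2-H^2\right)\quad\text{for all }H.
\end{equation}

\begin{lemma}\label{trivial}
Let $N=\sum_a\kappa_aL_a$ be a finite real combination with $N\cdot H=0$ for every divisor $H$ on every model. Then $\sum\kappa_a\hh_a(Y)=0$ for every curve $Y$. Moreover, if $dd^ch=-[N]$ on some model, then for every $\epsilon>0$ we have $|\sum\kappa_ag_a-h|\leq\epsilon\ell+C_\epsilon$ on $S$.
\end{lemma}

\begin{proof}
Let $\pi$ be a morphism of models. Upstairs, $N$ differs from $\pi^*N$ by an exceptional divisor that is numerically trivial, and hence zero. So $N$ is pulled back from a single model. By \eqref{approx}, this pullback differs from $\sum\kappa_ad^{-n}A_n$ by at most $Cd^{-n}\partial$. Intersect with $Y$ for the first claim. For the second, compare Green functions and use \eqref{green}. In both cases, take $n$ large.
\end{proof}

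\begin{lemma}\label{barrier}
If $L_a\cdot L_b>0$, there are $\delta>0$ and a psh function $\theta\not\equiv-\infty$ on $S$ with $\theta\leq g_a+g_b-\delta\ell$. Moreover, $\hh_a(Y)+\hh_b(Y)\geq\delta\deg Y$ for all but finitely many curves $Y$.
\end{lemma}

\begin{proof}
The nef divisors $d^{-n}(A_n+B_n)$ have self-intersection tending to $2L_a\cdot L_b$. By Siu's criterion, $d^{-n}(A_n+B_n)-(2Cd^{-n}+\delta)\partial$ is big for $n$ large and $\delta$ small. A section of its $r$-th multiple is a regular function $P$ on $S$. Take $\theta=r^{-1}\log|P|$ minus a constant. The second claim holds for $Y\not\subset\{P=0\}$.
\end{proof}

\subsection{Results used}
Let $f$ be a rational map that is not PCF, with Julia set $J$ and measure of maximal entropy $\mu$. Let $V$ be a disc meeting $J$, and let $\kappa>0$. A {\bf $\kappa$-symmetry} is a holomorphic map $\sigma:V\to\bP^1$ with $\kappa\,\sigma^*\mu=\mu$ on $V$.
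\begin{enumerate}
\item[(Z)] The measure $\mu$ is singular with respect to area \cite{Zd}.
\item[(L)] A compact family of $\kappa$-symmetries is finite \cite[Theorem 1]{Le}.
\item[(JX)] The graph of a $\kappa$-symmetry lies in an irreducible algebraic curve that is preperiodic for $f\times f$ \cite[Theorem 1.7]{JX2}.
\end{enumerate}
In (JX), the cited result allows different iterates in the two factors; comparing degrees shows that they are equal. We use two further results about families.
\begin{enumerate}
\item[(D)] The parameters at which $k$ marked critical points land transversely on repelling cycles are dense in the support of the wedge product of their $k$ bifurcation currents \cite[Theorem 1.1]{Du}.
\item[(E)] Let a family over a curve be defined over $\Qbar$, with $T_a\neq0$ and $T_b\neq0$. If $a$ and $b$ are both preperiodic at infinitely many parameters, then $T_a$ and $T_b$ are proportional. This follows from the equidistribution theorem \cite[Theorem 6.2.3]{YZ}.
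\end{enumerate}

\bigskip
\section{Rigidity of bifurcation currents}

Invariant curves of $f\times f$ are studied in general in \cite{Pa}. We need only an elementary case.

\begin{lemma}\label{invariant}
Suppose that $f$ has independent critical points. Let $\Gamma\subset\bP^1\times\bP^1$ be an irreducible curve that is preperiodic for $f\times f$ and is neither horizontal nor vertical. Then $f^k(x)=f^l(y)$ on $\Gamma$ for some $k,l\geq0$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is invariant under $f^N\times f^N$. Let $h$ be the induced map on the normalization of $\Gamma$, and view $x,y$ as functions there. Fix a critical point $c$. It has infinitely many iterated preimages, so we can choose a point $P$, unramified for $x$ and $y$, with $f^k(x(P))=c$ for some $k$. The orbit of $P$ is infinite, so $h^r(P)$ is unramified for $x$ and $y$ when $r$ is large. Hence $f^{rN}$ has the same local degree at $x(P)$ and at $y(P)$. Thus $c'=f^l(y(P))$ is critical for some $l$. The invariant curve $(f^k\times f^l)(\Gamma)$ contains $(c,c')$, so $c'=c$ by independence. It then contains the infinitely many points $(f^{rN}(c),f^{rN}(c))$, so it is the diagonal.
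\end{proof}

\begin{proposition}\label{rigid}
Let $f$ be a non-special family over a curve or a surface $X$. Let $a,b$ belong to different critical points, and let $\kappa>0$.
\begin{enumerate}
\item There is no open subset of $X$ on which $T_b=\kappa T_a\neq0$.
\item Suppose that $\dim X=2$ and $T_a\wedge T_b\neq0$. If neither $a'$ nor $b'$ belongs to the same critical point as $b$, then $T_a+T_b\neq\kappa(T_{a'}+T_{b'})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with (2), and suppose that equality holds.

\smallskip\noindent{\it Step 1: nested boxes.}
By (D), there is a parameter $t_0$ at which $a_m,b_m$ land transversely on repelling points fixed by some $f^N$. Take linearizing coordinates at these points, depending holomorphically on $t$. The positions of $a_m(t)$ and $b_m(t)$ in them are local coordinates on $X$ at $t_0$.

Inside the two linearization domains, choose small discs $V_1,V_2$ centered at repelling periodic points that are not postcritical. Replace $N$ by a multiple. Then, for $t$ near $t_0$, the map $f_t^N$ has on each $V_i$ two inverse branches with disjoint images, relatively compact in $V_i$, and with derivatives less than $1/4$. For $r$ large and $n_0=m+rN$, the equations $a_{n_0}(t)=u$, $b_{n_0}(t)=v$ have a solution $t=P_0(u,v)$ near $t_0$ that is holomorphic on $V_1\times V_2$. Its derivative is as small as we wish.

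Choose sequences $(\gamma_j)$ and $(\gamma'_j)$ of branches on $V_1$ and $V_2$. Define $P_{j+1}(u,v)$ as the fixed point of the contraction
$$t\mapsto P_j(\gamma_{j,t}(u),\gamma'_{j,t}(v)).$$
With $n_j=n_0+jN$, we get $(a_{n_j},b_{n_j})\circ P_j=\mathrm{id}$ and $\sup\|dP_{j+1}\|\leq\frac12\sup\|dP_j\|$. The images of the $P_j$ are nested and shrink to a point $t_*$. At $t_*$, the points $a_{n_j}$ and $b_{n_j}$ lie in the expanding Cantor sets of $V_1$ and $V_2$, with the chosen itineraries.

For a fixed sequence $(\gamma_j)$, the uncountably many points $t_*$ lie on a holomorphic disc parameterized by $v$. Different sequences give disjoint discs. So the points $t_*$ are not covered by countably many algebraic curves, and we can choose $t_*$ such that $f_*=f_{t_*}$ has independent critical points. Let $\mu$ be the measure of maximal entropy of $f_*$.

\smallskip\noindent{\it Step 2: limits.}
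Put $\Psi_j=a'_{n_j}\circ P_j$ and $\Psi'_j=b'_{n_j}\circ P_j$. Pulling back our identity by $P_j$ and multiplying by $d^{n_j}$ gives
$$(P_j,u)^*\hat T+(P_j,v)^*\hat T=\kappa\big((P_j,\Psi_j)^*\hat T+(P_j,\Psi_j')^*\hat T\big).$$
The left side converges to $u^*\mu+v^*\mu$, with uniformly convergent potentials. If $(\Psi_j)$ were not normal, Zalcman's lemma would give shrinking affine discs along which it converges to a nonconstant map $\C\to\bP^1$. On these discs the mass of the left side would tend to $0$, and that of the right side would not. So $(\Psi_j)$ is normal, and likewise $(\Psi'_j)$. Every limit $(\Psi,\Psi')$ satisfies
\begin{equation}\label{limit}
u^*\mu+v^*\mu=\kappa(\Psi^*\mu+\Psi'^*\mu).
\end{equation}

\smallskip\noindent{\it Step 3: separation of variables.}
Suppose that $\Psi^*\mu\neq0$ and that $\Psi$ depends on both variables. Then there is a point where $\Psi$ takes a value in the Julia set and both partial derivatives are nonzero. Restricting \eqref{limit} to the lines $v=v_0$ gives $\kappa\Psi(\cdot,v_0)^*\mu\leq\mu$. Average this over $v_0$. Near our point, the solution $u$ of $\Psi(u,v_0)=z$ is a local biholomorphism in $v_0$ for each $z$. So the average has a nonzero absolutely continuous part, contrary to (Z). The same argument applies to $\Psi'$.

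Restricting \eqref{limit} to horizontal and vertical lines now shows that one of $\Psi,\Psi'$ is a $\kappa$-symmetry in $u$ and the other is a $\kappa$-symmetry in $v$. We also have
$$\Psi_{j+1}(u,v)=f_t^N\big(\Psi_j(\gamma_{j,t}(u),\gamma'_{j,t}(v))\big),\qquad t=P_{j+1}(u,v),$$
and similarly for $\Psi'_j$. So the two roles cannot be exchanged between $j$ and $j+1$ once $j$ is large. After renaming, every limit of $(\Psi_j)$ is a $\kappa$-symmetry $\sigma(v)$.

\smallskip\noindent{\it Step 4: a collision at $t_*$.}
These limits form a compact family, which is finite by (L). By (JX) and Lemma \ref{invariant}, each satisfies $f_*^k\circ\sigma=f_*^l$ for some $k,l$. Pulling back $\mu$ gives $d^{k-l}=\kappa$, so one pair $(k,l)$ serves for all of them, and we may assume that $N$ divides $l$. At $t_*$ we have $a'_{n_j}=\Psi_j(a_{n_j},b_{n_j})$. Therefore the distance from $a'_{n_j+k}(t_*)$ to $b_{n_j+l}(t_*)$ tends to $0$. The second sequence is an orbit of $f_*^N$ in an expanding Cantor set, so the two orbits eventually coincide. This contradicts independence and proves (2).

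\smallskip
For (1), we may restrict to a very general curve, chosen so that $T_b$ remains nonzero on the open set. Apply Steps 1, 2 and 4 there with the single variable $v$ and with $\Psi_j=a_{n_j}\circ P_j$. Every limit is directly a $\kappa$-symmetry.
\end{proof}

\begin{corollary}\label{big}
Let $f$ be a non-special family over a surface $S$. If $a,b$ belong to different critical points, then $L_a\cdot L_b>0$ and $T_a\wedge T_b\neq0$.
\end{corollary}

\begin{proof}
By \eqref{mass} the two claims are equivalent. Suppose that they fail. Let $\Lambda\subset S$ be a very general linear section. It is non-special, so $T_a$ and $T_b$ are nonzero on it. Spread out $(S,\Lambda,f)$ over a smooth irreducible variety $B$ defined over $\Qbar$, so that our data form the fiber over a point $\beta_*$ that is generic over $\Qbar$. Shrink $B$ so that all fibers are families in our sense.

The fibers over generic points are conjugate to the given one, so they satisfy $L_a\cdot L_b=0$ and hence $T_a\wedge T_b=0$. Generic points are dense in $B(\C)$ and the potentials are continuous. So $T_a\wedge T_b=0$ on every fiber $S_\beta$.

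Take $\beta\in B(\Qbar)$ close to $\beta_*$, so that $T_a$ and $T_b$ are nonzero on $\Lambda_\beta$. On $S_\beta$, the class $N=L_a/(L_a\cdot\partial)-L_b/(L_b\cdot\partial)$ has $N\cdot\partial=N^2=0$. By \eqref{approx} and \eqref{hodge}, it satisfies the hypothesis of Lemma \ref{trivial}. Hence $b$ is preperiodic along every curve along which $a$ is preperiodic. By Montel's theorem, $a$ is preperiodic at infinitely many points of $\Lambda_\beta$, and each of them lies on such a curve. By (E), the measures $T_a$ and $T_b$ are proportional on $\Lambda_\beta$. Letting $\beta\to\beta_*$, they are proportional on $\Lambda$. This contradicts Proposition \ref{rigid}(1).
\end{proof}

\bigskip
\section{The geometry of collision curves}\label{geometry}

\subsection{A bound for the genus}
For a compact surface $\Phi$, let $\chi^-(\Phi)$ be the sum of $\max(0,-\chi)$ over its components. We write $\gen(Z)$ for the geometric genus of a curve $Z$.

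\begin{lemma}\label{MW}
Let $Z$ be a compact Riemann surface and $\Sigma\subset Z$ a nonempty finite set. Consider an algebraic family of smooth one-pointed curves of genus $\gamma\geq2$ over $Z\setminus\Sigma$. Let $\psi$ be the degree of the cotangent class at the marked point, pulled back by $Z\to\overline{\mathcal M}_{\gamma,1}$. Let $\Phi\subset Z\setminus\Sigma$ be a compact subsurface, possibly empty, on whose components the monodromy of the pointed family is trivial. If $Z\setminus\Phi$ has $k$ components, then
$$\psi\leq 2\gen(Z)-2+\#\Sigma-\chi^-(\Phi)+2k .$$
\end{lemma}

\begin{proof}
Adding a level structure gives a finite cover, unramified over $Z\setminus\Sigma$, over which the family extends to a stable one. The inequality descends from such a cover, so we assume that the family is stable over $Z$.

Base the universal cover of each smooth fiber at the marked point. Geodesic rays identify the circle of tangent directions at that point with the circle at infinity. So the circle bundle of the tangent line is flat over $Z\setminus\Sigma$, and its holonomy factors through the monodromy of the pointed family \cite{Mo}.

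Near a point of $\Sigma$, trivialize the tangent line across the special fiber. The local monodromy is a product of twists about the vanishing cycles. By stability, there is an essential loop at the marked point that avoids these cycles. The monodromy fixes this loop and its initial direction. The endpoint at infinity of its iterated lift is thus a flat section around the puncture, homotopic to our trivialization. Hence $-\psi$ is the Euler number of the flat bundle relative to flat sections at the punctures. On a connected surface of genus $p$ with $s$ punctures, the Milnor--Wood inequality bounds the absolute value of such a number by $\max(0,2p-2+s)$ \cite{Wo,BIW}.

Now cut along the $r$ circles of $\partial\Phi$. The holonomy is trivial on them, so we may cap each side with a disc carrying the trivial flat bundle. The Euler number is the sum of those of the pieces, and the pieces coming from $\Phi$ contribute $0$. The other $k$ pieces contribute, in absolute value, at most
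$$\sum_i(2p_i-2+s_i)+2k=-\chi(Z\setminus\Sigma)+\chi(\Phi)-r+2k .$$
Finally, $\chi(\Phi)-r\leq-\chi^-(\Phi)$, since each component of $\Phi$ has a boundary.
\end{proof}

\subsection{Collision curves}
For the rest of this section and the next, $f$ is a non-special family over a surface $S$, and $a,b$ belong to different critical points. Put
$$L=L_a+L_b,\qquad g=g_a+g_b,\qquad T=dd^cg,\qquad \hh=\hh_a+\hh_b .$$
By Corollary \ref{big}, $L^2>0$. An irreducible curve $Z\subset S$ is a {\bf collision curve of time $n\geq1$} if $a_n=b_n$ on $Z$ but $a_{n-1}\not\equiv b_{n-1}$ on $Z$. There are finitely many for each $n$. So $n\to\infty$ along any sequence of distinct collision curves.

Define $w$ by $F(P)\wedge F(Q)=(P\wedge Q)\,w(P,Q)$. It has bidegree $(d-1,d-1)$. Put
$$q_j=(d-1)d^{j-1},\qquad D=q_n,\qquad \Delta_n=w(\tilde a_{n-1},\tilde b_{n-1}).$$
The regular function $\Delta_n$ is nonzero, and it vanishes on each collision curve $Z$ of time $n$. By \eqref{green}, $\log|\Delta_n|\leq Dg+C\ell$. So on every model,
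\begin{equation}\label{div}
\dv\Delta_n=Z+R-DL-C\partial\quad\text{with } R\geq0 .
\end{equation}

For $j\geq3$, let $W_{j,t}\subset\bP^1\times\bP^1$ be the curve $w(F_t^{j-1}(x),F_t^{j-1}(y))=0$. It has bidegree $(q_j,q_j)$.

\begin{lemma}\label{section}
There is a Zariski-dense open set $S_j\subset S$ over which these curves form a smooth family $\cW_j\to S_j$ with connected fibers of genus at least $2$. Let $Z$ be a collision curve of time $n\geq j$ that meets $S_j$. Pull back $\cW_j$ to the normalization of $Z$, mark the point $(a_{n-j},b_{n-j})$, and let $\Sigma$ be the set of points not lying over $S_j$. Then
$$\psi\geq(1-2/q_j)\,D\,\hh(Z)-C_j\deg Z\quad\text{and}\quad\#\Sigma\leq C_j\deg Z .$$
\end{lemma}

\begin{proof}
Suppose that $f_t$ has independent critical points. Let $(x,y)\in W_{j,t}$, and put $x'=f_t^{j-1}(x)$ and $y'=f_t^{j-1}(y)$. If $x'\neq y'$, the curve can be singular at $(x,y)$ only if both $x$ and $y$ are critical for $f_t^j$. Then $x'$ and $y'$ are distinct points of the critical orbits with the same image, which is impossible. If $x'=y'$, this point is a simple critical point and is not postcritical. So both partial derivatives of the equation are nonzero. Thus $W_{j,t}$ is smooth. It is connected because it is ample, and its genus is $(q_j-1)^2$. Take for $S_j$ a principal open set on which smoothness holds.

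The relative canonical bundle of $\cW_j$ is $\mathcal O(q_j-2,q_j-2)$. It is also the pullback of the cotangent class under $\cW_j\to\mathcal M_{\gamma,1}$. Choose a normal compactification of $\cW_j$ that maps to $\bP^1\times\bP^1$, to a model of $S$, and to the coarse space of $\overline{\mathcal M}_{\gamma,1}$. There the two $\mathbb Q$-line bundles differ by a divisor lying over the complement of $S_j$. This divisor is bounded on both sides by a multiple of the pullback of that complement, which meets $Z$ in at most $C_j\deg Z$ points counted with multiplicity. This bounds $\#\Sigma$ and gives
$$\psi\geq(q_j-2)\big(\deg(a_{n-j}|_Z)+\deg(b_{n-j}|_Z)\big)-C_j\deg Z .$$
Now apply \eqref{degree} and $q_jd^{n-j}=D$.
\end{proof}

\begin{proposition}\label{giant}
Along any sequence of distinct collision curves $Z$, we have
$$\hh(Z)\sim DL^2,\qquad 2\gen(Z)\sim D^2L^2,\qquad Z\cdot H=D\,(L\cdot H+o(1))$$
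for every fixed divisor $H$ on any model. In particular $\hh_c(Z)=D(L\cdot L_c+o(1))$ for every marked point $c$, and $R\cdot H=o(D)$ in \eqref{div}.
\end{proposition}

\begin{proof}
By Lemma \ref{barrier}, $\hh(Z)\geq\delta\deg Z$ eventually. Apply Lemma \ref{MW} with $\Phi$ empty and Lemma \ref{section}. Since $j$ is arbitrary and $D\to\infty$, we get
\begin{equation}\label{lower}
2\gen(Z)\geq(1-o(1))\,D\,\hh(Z).
\end{equation}

Fix $i$ large, take a model on which $a_i,b_i$ are morphisms, and put $M_i=d^{-i}(A_i+B_i)$. Then $M_i$ is nef, $M_i^2=L^2+O(d^{-i})$, and $M_i\cdot Z=\hh(Z)(1+O(d^{-i}))$. Let $K$ be the canonical class of the model. As $\partial$ is big, $K\cdot Z\leq C_i\deg Z$ for all but finitely many $Z$. Adjunction and the Hodge index theorem give
\begin{equation}\label{upper}
2\gen(Z)-2-C_i\deg Z\ \leq\ Z^2\ \leq\ \frac{(M_i\cdot Z)^2}{M_i^2}=(1+O(d^{-i}))\,\frac{\hh(Z)^2}{L^2}.
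\end{equation}
On the other hand, intersecting \eqref{div} with $M_i$ and letting $i\to\infty$ gives $\hh(Z)\leq DL^2+C$. Together with \eqref{lower} and \eqref{upper}, this proves the first two asymptotics.

It also shows that $Z^2\geq(1-o(1))D^2L^2$ on each of our models. Write $Z/D=\lambda M_i+N$ with $N\cdot M_i=0$. Then $|\lambda-1|$ and $-N^2$ are both $O(d^{-i})+o(1)$. Given $H$, choose the models to dominate the one on which $H$ is defined. The last factor of \eqref{hodge} is then bounded independently of $i$. Letting first $n$ and then $i$ tend to infinity gives the third asymptotic. The remaining claims follow from \eqref{approx} and \eqref{div}.
\end{proof}

\begin{remark}\label{height}
Suppose that $S$ is fibered over a curve $B$, with fiber class $H$. Horizontal curves $Z$ are the algebraic points of a curve over $\C(B)$, and $\deg Z/(Z\cdot H)$ is a Weil height for them. We have $L\cdot H>0$ by the Hodge index theorem. So by Proposition \ref{giant}, the heights of the collision points converge to $(L\cdot\partial)/(L\cdot H)$. In particular they are bounded.
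\end{remark}

\bigskip
\section{Two collisions on one curve}

\begin{proposition}\label{two}
Let $(a,b)$ and $(a',b')$ belong to two different unordered pairs of critical points. Then only finitely many curves in $S$ are collision curves for both.
\end{proposition}

\begin{proof}
Suppose that there is an infinite sequence of such curves $Z$. We use primes for the objects attached to $(a',b')$, with one change. By Proposition \ref{giant}, $D'/D$ tends to some $\kappa>0$, and $N=L-\kappa L'$ satisfies the hypothesis of Lemma \ref{trivial}. We put $g'=\kappa(g_{a'}+g_{b'})$ and $T'=dd^cg'$. We will show that $T=T'$. After exchanging $a$ and $b$ if necessary, this contradicts Proposition \ref{rigid}(2) and Corollary \ref{big}.

Along a subsequence, $D^{-1}\log|\Delta_n|\to U$ and $D^{-1}\log|\Delta'_{n'}|\to U'$. Each limit is either psh, with convergence in $L^1_{\rm loc}$, or identically $-\infty$. We have $U\leq g$ and $U'\leq g'$.

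\smallskip\noindent{\it Step 1: $U=g$ on $\supp T$, and $U'=g'$ on $\supp T'$.}
Suppose that $U<g$ at a point of $\supp T$. By Hartogs' lemma, $|\Delta_n|\leq e^{D(g-\epsilon)}$ on a fixed ball about this point. So the spherical distance from $a_n$ to $b_n$ tends to $0$ uniformly on that ball. The geodesic homotopy between them gives $a_n^*\omega-b_n^*\omega=d\beta_n$ with $|\beta_n|\leq C(|da_n|+|db_n|)$. The $L^2$ norms of $da_n$ and $db_n$ are $O(d^{n/2})$. Dividing by $d^n$, we get $T_a=T_b\neq0$ on the ball, contrary to Proposition \ref{rigid}(1). The same argument applies to $U'$.

By Proposition \ref{giant}, $[Z]/D\to dd^cU$. Since $T$ has continuous potentials, Step 1 gives
\begin{equation}\label{wedge}
T\wedge[Z]/D\ \longrightarrow\ dd^c(UT)=dd^c(gT)=T\wedge T .
\end{equation}

\smallskip\noindent{\it Step 2: $\supp(T\wedge T)\subset\supp T'$.}
Otherwise there is an open set $\Omega\Subset S\setminus\supp T'$ of mass $m>0$ for $T\wedge T$. We will see that much of the topology of $Z$ lies over $\Omega$, where the family attached to $(a',b')$ cannot detect it.

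Fix $j\geq3$ with $2L^2/q_j<m/4$. The measure $T\wedge T$ gives no mass to curves. By the Vitali--Besicovitch theorem, we can choose finitely many small Euclidean balls of $S$, with disjoint closures in $\Omega\cap S_j$, that carry mass greater than $m/2$. Take them so small that $\cW_j$ is smoothly trivial near each closed ball. The iterates of $a'$ and $b'$ are equicontinuous on $\Omega$. So we may also assume that, for every $Z$, the section $(a'_{n'-j},b'_{n'-j})$ sends the part of $Z$ over each ball into a contractible subset of $\cW_j$. Fix slightly smaller concentric balls that still carry mass greater than $m/2$.

Let $P=(t,a_{n-j},b_{n-j})$ be the map from the normalization of $Z$ to $\cW_j$. Over the balls, $Z$ has area $O(D)$ and $P$ has area $O(D^2)$. By the coarea formula and the Cauchy--Schwarz inequality, we can choose intermediate radii, regular for $Z$, with the following property. If $\Phi$ is the part of the normalization over the resulting closed balls, then $P|_{\partial\Phi}$ has length $O(D^{3/2})$.

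\smallskip
{\it An upper bound for $\chi^-(\Phi)$.} The pointed family attached to $(a',b')$ has trivial monodromy on $\Phi$. The complement of $\Phi$ has $O(D)$ components. Indeed, at most $\deg Z$ of them contain a point at infinity. By the maximum principle, any other component has boundary on two different spheres. It therefore contains a point at a fixed positive distance from the nearest ball. By Lelong's inequality it has area bounded below inside a fixed compact set, where $Z$ has total area $O(D)$.

Lemma \ref{section} and Proposition \ref{giant} give $\psi'\geq(1-2/q_j-o(1))\,2\gen(Z)$. By Lemma \ref{MW},
\begin{equation}\label{chiupper}
\chi^-(\Phi)\leq(2L^2/q_j+o(1))\,D^2 .
\end{equation}

\smallskip
{\it A lower bound for $\chi^-(\Phi)$.} Let $W$ be a closed hyperbolic surface with area form $dA$. Every smooth map $p$ from a compact oriented surface $\Phi$ to $W$ satisfies
\begin{equation}\label{iso}
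\Big|\int_\Phi p^*dA\Big|\leq2\pi\chi^-(\Phi)+C_W\operatorname{length}(p|_{\partial\Phi}).
\end{equation}
To see this, homotope each boundary curve to a closed geodesic or a point. This sweeps out an area bounded by a multiple of the length. Then straighten a triangulation, as in \cite[Chapter 6]{Th}.

Over each ball, trivialize $\cW_j$ with fiber $W$, and let $p$ be the composition of $P$ with the projection to $W$. Let $\omega_1,\omega_2$ be the pullbacks of $\omega$ from the two factors of $\bP^1\times\bP^1$. Over the ball, the forms $dA/2\pi$ and $(q_j-2)(\omega_1+\omega_2)$ have the same integral on fibers. So they differ by the differential of a bounded smooth form. By Stokes' theorem and \eqref{iso},
$$\chi^-(\Phi)\geq(q_j-2)\int_\Phi(a_{n-j}^*\omega+b_{n-j}^*\omega)-O(D^{3/2}).$$
By \eqref{green}, the integrand is $d^{n-j}T$ plus $dd^c$ of a function that is bounded on $\Omega$ independently of $n$. Test it against a cutoff supported in the smaller balls and use \eqref{wedge}. Since $q_j\geq4$, we obtain
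$$\chi^-(\Phi)\geq(1-2/q_j)\,D^2\,m/2-o(D^2)\geq(m/4-o(1))\,D^2 .$$
This contradicts \eqref{chiupper}.

\smallskip\noindent{\it Step 3: $T=T'$.}
Work on a fixed model. By \eqref{div} and Proposition \ref{giant}, applied with $H$ ample, the currents $D^{-1}[\dv(\Delta_n/\Delta'_{n'})]$ converge to $-[N]$. Hence $U=U'+h$, where $dd^ch=-[N]$ on the model. In particular $h$ is pluriharmonic on $S$. Put $g''=g'+h$. By Lemma \ref{trivial}, $|g''-g|\leq\epsilon\ell+C_\epsilon$ for every $\epsilon>0$. By Steps 1 and 2, $g''=g$ on $\supp(T\wedge T)$.

Take $\theta$ from Lemma \ref{barrier} and $0<\eta<1$. The psh function $(1-\eta)g''+\eta\theta$ is smaller than $g$ on $\supp(T\wedge T)$ and outside a compact set. Off $\supp(T\wedge T)$, the function $g$ is maximal \cite{BT}. So $(1-\eta)g''+\eta\theta\leq g$ everywhere, and letting $\eta\to0$ gives $g''\leq g$. Exchanging the two pairs gives $g\leq g''$. Thus $T=T'$.
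\end{proof}

\bigskip
\section{Proofs of Theorems \ref{curves}, \ref{hypersurfaces}, and \ref{irreducible}}

\begin{proof}[Proof of Theorem \ref{hypersurfaces}]
Suppose that there are infinitely many such hypersurfaces. Replace $X$ by a finite cover of a Zariski-open subset that carries a family; this loses only finitely many of them. A very general linear section $S$ of dimension $2$ is irreducible and non-special. It contains an infinite sequence of distinct irreducible curves $Z$ along which $\zeta\leq2d-4$.

Pass to a subsequence so that the partition of the marked critical points into grand orbits along $Z$ is constant, and so is the set of preperiodic ones. If $c,c'$ lie in the same infinite grand orbit, there is a unique integer $s$ with $f^{n+s}(c)=f^n(c')$ on $Z$ for all large $n$. We may assume that each such $s$ is constant or tends to $\pm\infty$.

Call the pair {\it colliding} if $s$ is constant. Ordering it so that $s\geq0$, all but finitely many $Z$ are then collision curves for $(f^s(c),c')$. Call a critical point $c$ {\it small} if $\hh_c(Z)=o(\deg Z)$. Preperiodic points are small. If $s\to+\infty$, then $c$ is small, because $\hh_c(Z)=d^{-s}\hh_{c'}(Z)\leq Cd^{-s}\deg Z$.

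Suppose that no pair is colliding. Then each infinite grand orbit contains at most one critical point that is not small. So at least two critical points are small, contrary to Corollary \ref{big} and Lemma \ref{barrier}.

Suppose that some pair is colliding, and let $L$ be its class as in Section \ref{geometry}. For every critical point $c$ we have $L\cdot L_c>0$ by Corollary \ref{big}. By Proposition \ref{giant}, no critical point is small. So none is preperiodic, and every pair in a common grand orbit is colliding. Since $\zeta\leq2d-4$, there are two different such pairs. This contradicts Proposition \ref{two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Let $X$ be the smallest subvariety of $\M_d$ that is defined over $\Qbar$ and contains $C$. It is irreducible and non-special, and $\dim X\geq2$. Spread $C$ out to an irreducible family of curves $\mathcal C\to B$ over $\Qbar$, with $C$ the fiber over a generic point. The map $\mathcal C\to X$ is dominant.

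Let $x\in C\cap\M_d^{[2]}$, and let $\mathcal Z$ be its closure in $\mathcal C$ over $\Qbar$. The relations satisfied by $x$ hold on all of $\mathcal Z$. So $\mathcal Z$ dominates $B$ but not $X$, and it is a hypersurface of $\mathcal C$ that meets $C$ in finitely many points. Only finitely many hypersurfaces of $\mathcal C$ have image of codimension at least $2$ in $X$. Each hypersurface of $X$ is dominated by only finitely many hypersurfaces of $\mathcal C$. So infinitely many points $x$ would give infinitely many hypersurfaces of $X$ inside $\M_d^{[2]}$, contrary to Theorem \ref{hypersurfaces}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irreducible}]
Put $a=f^s(c_i)$ and $b=c_j$. The set in question has pure codimension $1$, and a given hypersurface is the closure of one of its components for at most one $n$. So we may shrink $X$ and cut it down to a very general surface $S$. Distinct components then give distinct collision curves of time $n$.

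Let $H$ be ample on a model of $S$. By \eqref{div}, the collision curves of time $n$ have total $H$-degree at most $D\,L\cdot H+O(1)$. By Proposition \ref{giant}, each of them has $H$-degree $D(L\cdot H+o(1))$. So there is at most one when $n$ is large.

For existence, use Corollary \ref{big} and (D) to find a parameter at which $a$ and $b$ land transversely on repelling cycles. Restrict to the local curve along which $b$ stays on its cycle. Along each residue class of $n$ modulo a common period, suitable rescalings of $a_{n-1}$ converge to a Poincar\'e function. Such a function takes every value in the Julia set. By Hurwitz's theorem, for every large $n$ there is a parameter at which $a_{n-1}$ is a preimage of $b_n$ different from $b_{n-1}$.
\end{proof}

\bigskip
\begin{thebibliography}{DGKNTY}

\bibitem[BD]{BD} M.~Baker and L.~DeMarco. Special curves and postcritically finite polynomials. {\em Forum Math. Pi} {\bf 1} (2013), e3.

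\bibitem[BT]{BT} E.~Bedford and B.~A. Taylor. A new capacity for plurisubharmonic functions. {\em Acta Math.} {\bf 149} (1982), 1--40.

\bibitem[BMZ]{BMZ} E.~Bombieri, D.~Masser, and U.~Zannier. Finiteness results for multiplicatively dependent points on complex curves. {\em Michigan Math. J.} {\bf 51} (2003), 451--466.

\bibitem[BE]{BE} X.~Buff and A.~Epstein. Bifurcation measure and postcritically finite rational maps. In {\em Complex dynamics}, 491--512. A K Peters, 2009.

\bibitem[BIW]{BIW} M.~Burger, A.~Iozzi, and A.~Wienhard. Higher Teichm\"uller spaces: from $\mathrm{SL}(2,\mathbb R)$ to other Lie groups. In {\em Handbook of Teichm\"uller theory IV}. Eur. Math. Soc., 2014.

\bibitem[CGMM]{CGMM} Z.~Chatzidakis, D.~Ghioca, D.~Masser, and G.~Maurin. Unlikely, likely and impossible intersections without algebraic groups. {\em Rend. Lincei Mat. Appl.} {\bf 24} (2013), 485--501.

\bibitem[DGKNTY]{DGKNTY} L.~DeMarco, D.~Ghioca, H.~Krieger, K.~D. Nguyen, T.~Tucker, and H.~Ye. Bounded height in families of dynamical systems. {\em Int. Math. Res. Not.} (2019), 2453--2482.

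\bibitem[DM1]{DM1} L.~DeMarco and N.~M. Mavraki. The geometry of preperiodic points in families of maps on $\bP^N$. arXiv:2407.10894.

\bibitem[DM2]{DM2} L.~DeMarco and N.~M. Mavraki. Dynamical relations on $\bP^1$, higher bifurcations, and arithmetic bigness. arXiv:2610.40147.

\bibitem[DMY]{DMY} L.~DeMarco, N.~M. Mavraki, and H.~Ye. Bounded geometry for PCF-special subvarieties. arXiv:2405.17343.

\bibitem[Du]{Du} R.~Dujardin. The supports of higher bifurcation currents. {\em Ann. Fac. Sci. Toulouse Math.} {\bf 22} (2013), 445--464.

\bibitem[DF]{DF} R.~Dujardin and C.~Favre. Distribution of rational maps with a preperiodic critical point. {\em Amer. J. Math.} {\bf 130} (2008), 979--1032.

\bibitem[FG]{FG} C.~Favre and T.~Gauthier. {\em The arithmetic of polynomial dynamical pairs}. Ann. of Math. Studies 214, Princeton, 2022.

\bibitem[GV]{GV} T.~Gauthier and G.~Vigny. The geometric dynamical Northcott and Bogomolov properties. arXiv:1912.07907.

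\bibitem[GN]{GN} D.~Ghioca and K.~D. Nguyen. A dynamical variant of the Pink--Zilber conjecture. {\em Algebra Number Theory} {\bf 12} (2018), 1749--1771.

\bibitem[GS]{GS} D.~Ghioca and N.~Shadgar. Collision parameters in higher-dimensional families of polynomials. arXiv:2611.05785.

\bibitem[JX1]{JX1} Z.~Ji and J.~Xie. DAO for curves. arXiv:2302.02583.

\bibitem[JX2]{JX2} Z.~Ji and J.~Xie. Local rigidity of Julia sets. arXiv:2302.02562.

\bibitem[Le]{Le} G.~Levin. Symmetries on Julia sets. {\em Math. Notes} {\bf 48} (1990), 1126--1131.

\bibitem[LSS]{LSS} G.~Levin, W.~Shen, and S.~van Strien. Transversality for critical relations of families of rational maps: an elementary proof. In {\em New trends in one-dimensional dynamics}, 201--220. Springer, 2019.

\bibitem[Mo]{Mo} S.~Morita. Characteristic classes of surface bundles and bounded cohomology. In {\em A f\^ete of topology}, 233--257. Academic Press, 1988.

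\bibitem[Pa]{Pa} F.~Pakovich. Invariant curves for endomorphisms of $\bP^1\times\bP^1$. {\em Math. Ann.} {\bf 385} (2023), 259--307.

\bibitem[Sm]{Sm} I.~Smith. Geometric monodromy and the hyperbolic disc. {\em Q. J. Math.} {\bf 52} (2001), 217--228.

\bibitem[Th]{Th} W.~Thurston. {\em The geometry and topology of three-manifolds}. Princeton lecture notes, 1979.

\bibitem[Wo]{Wo} J.~Wood. Bundles with totally disconnected structure group. {\em Comment. Math. Helv.} {\bf 46} (1971), 257--273.

\bibitem[Ya]{Ya} K.~Yamanoi. The second main theorem for small functions and related problems. {\em Acta Math.} {\bf 192} (2004), 225--294.

\bibitem[YZ]{YZ} X.~Yuan and S.-W. Zhang. Adelic line bundles on quasi-projective varieties. arXiv:2105.13587.

\bibitem[Zd]{Zd} A.~Zdunik. Parabolic orbifolds and the dimension of the maximal measure for rational maps. {\em Invent. Math.} {\bf 99} (1990), 627--649.

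\end{thebibliography}

\end{document}
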